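\documentclass[twoside,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\com}{\mathbb{C}}
\newcommand{\rat}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bpsi}{\bar{\psi}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
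\newcommand{\GW}{\operatorname{GW}}

\title{Gromov--Witten Theory of Singular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
To every complex projective variety $X$, with no condition on its singularities, we attach a cohomological field theory in all genera. It is cut out of the Gromov--Witten theory of a resolution by one idempotent of the quantum product defined by the exceptional curves. Our main result (Theorem \ref{main}) says that, up to Givental's group and change of coefficients, it does not depend on the resolution, which may be an orbifold. The construction recovers orbifold Gromov--Witten theory for canonical quotient singularities, and its state space always contains the intersection cohomology of $X$. The proof combines the orbifold Riemann--Roch calculation of Tseng, a splitting theorem for non-semisimple theories, and a Galois symmetry of the equivariant quantum cohomology of $\PP^1$.
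\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper constructs a Gromov--Witten theory, in all genera, for an arbitrary projective variety. We compare it with the known theories, relate it to intersection cohomology, and compute its rank for even-dimensional ordinary double points. Varieties are reduced, irreducible and defined over $\com$.

\subsection{Background: Singular Targets}
Orbifold Gromov--Witten theory \cite{CR}, \cite{AGV} applies to varieties with quotient singularities. Tseng \cite{Ts} extended the quantum Riemann--Roch theorem of Coates--Givental \cite{CG} to this setting. Part of his motivation was that the varieties of mirror symmetry are often singular and need not have crepant resolutions, so that one wants a theory of the singular variety itself.

The same need arises for other singularities, starting with ordinary double points. For these, the usual construction of a virtual class on the space of stable maps breaks down. One can pass to a resolution, but the answer then depends on the choice. For Hodge numbers this dependence was removed by Batyrev \cite{Ba}. For derived categories one looks for a small piece of the derived category of a resolution, see \cite{Ku}. We show that the Gromov--Witten theory of a resolution has a distinguished piece which does not depend on the choice.

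\subsection{Main Result: Independence of the Resolution}
Let $X$ be a projective variety. A {\em model} of $X$ is a birational morphism $\pi:\Y\to X$ from a smooth Deligne--Mumford stack with projective coarse moduli space. The Gromov--Witten classes of $\Y$ form a cohomological field theory (CohFT) on the cohomology $H^*(I\Y)$ of the inertia stack. We take this theory at a generic value of its parameters. Its coefficients then lie in a ring $K[[Q]]$, where $K$ is a field and $Q$ records curve classes {\em in $X$}.

Setting $Q=0$ leaves the curves contracted by $\pi$. None of them passes through a general point of $\Y$, so the classes vanishing at that point form a maximal ideal of the quantum product at $Q=0$. The unit of the corresponding local factor lifts to an idempotent over $K[[Q]]$, which we call {\em dominant}. We prove that any idempotent cuts out a factor of a CohFT in all genera (Theorem \ref{split}). Let $\GW(\Y/X)$ be the factor cut out by the dominant idempotent.

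\begin{thm}[=Theorem \ref{main}]\label{thm1}
For every projective variety $X$, the equivalence class $\GW(X)$ of $\GW(\Y/X)$ is independent of the model $\Y$.
\end{thm}

The equivalence relation is defined in Section \ref{equivalence}. It is generated by two kinds of moves.
\begin{enumerate}
\item Givental's operations: $R$-matrices, translations, and rescaling of the genus parameter.
\item Changes of coefficients $K[[Q]]\to K'[[Q]]$ which fix $Q$. Those used in the proof are formal changes of the parameters (``mirror maps''), inclusions of fields, and the two choices of a square root.
\end{enumerate}

\begin{rem}
\hfill
\begin{enumerate}[(i)]
\item The closest earlier results are in genus zero. They are Iritani's decomposition of the quantum connection of a blow-up \cite{I2}, the spectral decomposition of \cite{HYZZ}, and the theory of atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}. The idea of following local factors of big quantum cohomology through a weak factorization is taken from \cite{KKPY}, and our factor is a version of an atom relative to $X$. These works treat smooth varieties. The extension of Iritani's theorem to orbifolds is listed as open in \cite{CKK}. In higher genus, decompositions were obtained for toric stacks in \cite{I1}, using semisimplicity.
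\item For particular singularities there are other points of view, see \cite{MP} for symplectic cones and \cite{Ra} for conifolds.
\item Our proof uses the master space of \cite{I2}, but not shift operators or Fourier transforms. The way we organize the localization formula follows Givental \cite{G} and Coates--Givental--Tseng \cite{CGT}. Theorem \ref{split} is modelled on Teleman's classification \cite{Te}, which treats semisimple theories.
\end{enumerate}
\end{rem}

\subsection{Applications}
The new theory agrees with the existing ones.

\begin{thm}[=Theorem \ref{minimal}]\label{thm2}
Let $\pi:\Y\to X$ be a model such that $K_\Y$ is $\pi$-nef and all twisted sectors have age at least $1$. Then $\GW(X)$ is the whole Gromov--Witten theory of $\Y$.
\end{thm}

This covers smooth varieties, varieties with canonical quotient singularities, and varieties with a projective crepant resolution.

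Intersection cohomology has in general no natural ring structure. Our construction enlarges it to a Frobenius algebra which, up to extension of the field, depends only on $X$.

\begin{thm}[=Theorem \ref{ih} and Proposition \ref{nodes}]
At $Q=0$ the state space of $\GW(X)$ is a local Frobenius algebra and an $H^*(X)$-algebra. It contains $IH^*(X)$ as a direct summand of $H^*(X)$-modules. If $X$ has even dimension at least $4$ and its only singularities are $s$ ordinary double points, then the state space has dimension $\dim IH^*(X)+s$.
\end{thm}

\subsection{Towards numerical invariants}
Theorem \ref{thm1} produces an equivalence class of CohFTs. It does not single out rational numbers that count curves in $X$, and we prove no convergence or analytic continuation. In particular, the comparison of two crepant models implicit in Theorem \ref{thm2} is weaker than the conjecture of \cite{CoR}. Like orbifold Gromov--Witten theory, $\GW(X)$ is not invariant under smoothing. We do not know how to recover the invariants of a smoothing from it.

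\subsection{Plan of the paper}
Sections \ref{prelim} and \ref{formalism} are preparatory. The main theorem is stated in Section \ref{statement} and applied in Section \ref{applications}. Its proof occupies Section \ref{proofsec}. The splitting theorem is proved in Appendix \ref{splitproof}.

\section{Models and their Gromov--Witten classes}\label{prelim}

\subsection{Models}
An {\em orbifold} is a connected smooth proper Deligne--Mumford stack with projective coarse moduli space. A {\em model} of a projective variety $X$ is an orbifold $\Y$ with a morphism $\pi:\Y\to X$ which is an isomorphism over a dense open subset of $X$. An {\em elementary modification} $\Y'\to\Y$ is either the blow-up along a connected smooth closed substack of codimension at least two, or a root stack along a smooth divisor.

\begin{lemma}\label{chain}
Any two models of $X$ are joined by a chain of models in which, of any two neighbours, one is an elementary modification of the other.
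\end{lemma}
\begin{proof}
The destackification theorem \cite{BR} gives a sequence of elementary modifications $\Y'\to\Y$ such that the coarse space $Y'$ is smooth and $\Y'\to Y'$ is an iterated root stack along smooth divisors. No gerbe occurs, since the generic stabilizer is trivial. So we may assume that both models are smooth projective varieties. By \cite[Theorem 0.1.1]{AKMW} they are joined by blow-ups and blow-downs with smooth centres, in such a way that each intermediate variety has a projective morphism to one of the two. Each is therefore a model of $X$.
\end{proof}

\subsection{Gromov--Witten classes}
For an orbifold $\Y$ put $H_\Y=H^*(I\Y,\com)$, with the orbifold Poincar\'e pairing $\eta$. This is a super vector space, and we suppress Koszul signs. We use the moduli spaces, weighted virtual classes and descendant classes $\bpsi_i$ of \cite[Section 2]{Ts}. The cotangent classes of $\Mbar_{g,n}$ are written $\psi_i$. Let $\com[[q]]$ be the Novikov ring of effective numerical curve classes.

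For $a_i(z)\in H_\Y[[z]]$ and an even series $t(z)$, put
\[
\langle a_1,\dots,a_n\rangle^t_{g}=\sum_{\beta,m}\frac{q^\beta}{m!}\,\rho_*\Big(\prod_{i=1}^n\ev_i^*a_i(\bpsi_i)\prod_{j=n+1}^{n+m}\ev_j^*t(\bpsi_j)\cap[\Mbar_{g,n+m}(\Y,\beta)]^w\Big).
\]
Here $2g-2+n>0$ and $\rho$ is the stabilization map to $\Mbar_{g,n}$. When $t=\tau$ and the $a_i$ do not depend on $z$, we denote this class by $(\Omega^\Y_\tau)_{g,n}(a_1,\dots,a_n)$. The case $(g,n)=(0,3)$ defines the big quantum product $\star_\tau$.

We need the comparison of descendants with ancestors (\cite{KM}, \cite[Appendix 2]{CG}). Define $S_\tau=1+O(z^{-1})$ by
\[
\eta(S_\tau a,b)=\eta(a,b)+\sum_{\beta,m}\frac{q^\beta}{m!}\Big\langle\frac{a}{z-\bpsi},b,\tau,\dots,\tau\Big\rangle_{0,m+2,\beta}.
\]
Let $[\,\cdot\,]_+$ discard negative powers of $z$. Then
\begin{equation}\label{km}
\langle a_1,\dots,a_n\rangle^\tau_g=(\Omega^\Y_\tau)_{g,n}\big([S_\tau a_1]_+(\psi_1),\dots,[S_\tau a_n]_+(\psi_n)\big).
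\end{equation}
Indeed, $\bpsi_i-\rho^*\psi_i$ is the divisor on which the $i$-th marked point lies on a rational tail contracted by $\rho$, and (\ref{km}) follows by applying the splitting axiom repeatedly. This argument is valid for classes on $\Mbar_{g,n}$, and for orbifolds by \cite[Section 5.3]{AGV}.

\section{Givental's formalism for cohomological field theories}\label{formalism}

\subsection{Conventions}
Let $A$ be a $\com$-algebra, and $V$ a finite free super $A$-module with a perfect even supersymmetric pairing $\eta$. A {\em CohFT} on $V$ is a system of even $S_n$-equivariant maps
\[
\Omega_{g,n}:V^{\otimes n}\to H^*(\Mbar_{g,n},A),\qquad n\geq1,\quad 2g-2+n>0,
\]
whose pullbacks by the gluing maps are given by inserting the bivector $\eta^{-1}$ at the node. The rule $\eta(ab,c)=\Omega_{0,3}(a,b,c)$ makes $V$ a supercommutative algebra. We require this algebra to have a unit. We impose no axiom for the forgetful maps.

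\subsection{Three operations}
We recall the following from \cite{G} and \cite[Section 2]{PPZ}.

{\em Rescaling} by $c\in A^\times$ replaces $(\eta,\Omega_{g,n})$ by $(c^{-1}\eta,c^{g-1}\Omega_{g,n})$. It does not change the product, and it commutes with the other two operations.

{\em Translation} by an even series $T\in zV[[z]]$ is
\[
(T\Omega)_{g,n}(v_1,\dots,v_n)=\sum_{m\geq0}\frac1{m!}\,p_{m*}\Omega_{g,n+m}\big(v_1,\dots,v_n,T(\psi_{n+1}),\dots,T(\psi_{n+m})\big),
\]
where $p_m$ forgets $m$ points. If $T\in z^2V[[z]]$, the sum is finite and the product is unchanged. A linear term $T_1z$ is allowed when $T_1$ is topologically nilpotent, and the new product is then $ab(1-T_1)^{-1}$. Translations compose by addition.

Let $\Omega'$ be a CohFT on $(V',\eta')$. Let $R(z):V\to V'[[z]]$ be even with $R(0)$ invertible, and let $E(z,w)\in(V'\otimes V')[[z,w]]$ be even and symmetric. The {\em graph sum} with data $(\Omega',R,E)$ is the sum over stable graphs $\Gamma$ of $|\mathrm{Aut}\,\Gamma|^{-1}$ times the push-forward, by the gluing map, of the contraction of $\Omega'$ at the vertices, $R(\psi_i)v_i$ at the legs and $E(\psi,\psi')$ at the edges. Suppose that
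\begin{equation}\label{edge}
(z+w)E(z,w)=\eta'^{-1}-(R(z)\otimes R(w))\eta^{-1}.
\end{equation}
Then $R$ is called {\em symplectic}, and the graph sum is a CohFT, written $R\Omega'$. (Our $R$ is the $R^{-1}$ of \cite{PPZ}.) These operations can be composed and inverted, and $R(0)$ is an isomorphism of algebras. Moreover
\begin{equation}\label{commute}
T(R\Omega')=R(T'\Omega'),\qquad T'(z)=R(z)T(z).
\end{equation}
The proof of (\ref{commute}) in \cite{PPZ} uses only that $T$ is divisible by $z$.

The next lemma will spare us all explicit computations of edge terms.

\begin{lemma}\label{recognition}
If a graph sum with data $(\Omega',R,E)$ is a CohFT $\Omega$ on $(V,\eta)$, then (\ref{edge}) holds, so $\Omega=R\Omega'$.
\end{lemma}
\begin{proof}
Pull the graph sum back to a boundary divisor $\Mbar_{0,N}\times\Mbar_{0,N}$. The distinguished node either splits a vertex, contributing $\eta'^{-1}$, or is an edge of the graph, contributing $-(\psi+\psi')E$. So the pullback is $\Omega\otimes\Omega$ with the bivector
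\[
(R(z)^{-1}\otimes R(w)^{-1})\big(\eta'^{-1}-(z+w)E\big)
\]
inserted at the node. Let $D(z,w)$ be this bivector minus $\eta^{-1}$. By the gluing axiom, inserting $D$ gives zero. Suppose that $D\ne0$, and let $D_0$ be its homogeneous part of lowest degree. Insert $v,1,\dots,1$ on one component and $v',1,\dots,1$ on the other. In lowest degree we get $(\eta\otimes\eta)(D_0(\psi,\psi'),v\otimes v')=0$ for all $v,v'$. For large $N$ this forces $D_0=0$, a contradiction.
\end{proof}

\subsection{Factors}
The following theorem is proved in Appendix \ref{splitproof}.

\begin{theorem}\label{split}
Let $\Omega$ be a CohFT on $V$ over a local $\com$-algebra, and let $e\in V$ be an even idempotent.
\begin{enumerate}
\item There are CohFTs $\Omega_1$ on $eV$ and $\Omega_2$ on $(1-e)V$, and a symplectic $R$ with $R(0)=1$, such that $\Omega=R(\Omega_1\oplus\Omega_2)$.
\item If $R(0)=1$ and $R(\Omega_1\oplus\Omega_2)$ is again a direct sum of CohFTs on $eV$ and $(1-e)V$, then $R$ is block diagonal.
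\end{enumerate}
\end{theorem}

We call $\Omega_1$ the {\em factor of $\Omega$ cut out by $e$}. By (2) it is well defined up to a symplectic $R$. Together with (\ref{commute}) this gives:

\begin{corollary}\label{functorial}
Formation of the factor commutes with change of the base ring. If two CohFTs differ by the three operations, with $T\in z^2V[[z]]$, then so do the factors cut out by corresponding idempotents.
\end{corollary}

\section{The Gromov--Witten theory of a singular variety}\label{statement}

\subsection{The dominant factor}
For an orbifold $\Y$, let $\tau$ and $\tau'$ be the general points of two copies of the even part of $H_\Y$. Let $\Lambda_\Y=\com[[q]][[\tau,\tau']]$ be the ring of power series in their coordinates. It is a domain, and we write $K_\Y^{\circ}$ for its field of fractions. The {\em Gromov--Witten theory of $\Y$} is the CohFT
\[
\Omega^\Y=(\tau'z)\,\Omega^\Y_\tau
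\]
over $\Lambda_\Y$, that is, the translate of $\Omega_\tau^\Y$ by $\tau'z$. It carries the same information as the usual Gromov--Witten classes. Its product is $a\star_\tau b\star_\tau(1-\tau')^{-1}$, which has the same ideals as $\star_\tau$.

Fix a projective variety $X$. For a ring $K$, let $K[[Q]]$ be the Novikov ring of $X$ with coefficients in $K$. If $\pi:\Y\to X$ is a model, we regard $\Omega^\Y$ as a CohFT over the complete local ring $K^\circ_\Y[[Q]]$ through the substitution
\begin{equation}\label{subst}
q^\beta\mapsto q^\beta Q^{\pi_*\beta}.
\end{equation}

Choose a point $x$ in an open subset of $X$ over which $\pi$ is an isomorphism. Let $\epsilon_\Y:H_\Y\to\com$ be restriction to $x$. At $Q=0$ only curves contracted by $\pi$ contribute, and near $x$ these are constant. Hence at $Q=0$ we have
\[
\epsilon_\Y(a\star_\tau b)=\epsilon_\Y(a)\epsilon_\Y(b).
\]
So $\ker\epsilon_\Y$ is a maximal ideal of the finite-dimensional algebra $H_\Y\otimes K^\circ_\Y$. The corresponding local factor has residue field $K^\circ_\Y$, so it stays local after any extension of the field. Its unit lifts uniquely to an idempotent over $K^\circ_\Y[[Q]]$.

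\begin{definition}
This idempotent is the {\em dominant idempotent} $e_\Y$. The factor of $\Omega^\Y$ cut out by $e_\Y$ is denoted $\GW(\Y/X)$.
\end{definition}

\subsection{Equivalence}\label{equivalence}

\begin{definition}
Consider CohFTs over the rings $K[[Q]]$, for fields $K\supset\com$. A {\em change of coefficients} is base change along a continuous homomorphism of $\com[[Q]]$-algebras $K[[Q]]\to K'[[Q]]$. {\em Equivalence} is the relation generated by changes of coefficients, rescalings by $c\in K^\times$, translations by $T\in z^2V[[z]]$, and the action of symplectic $R$.
\end{definition}

A change of coefficients is injective, as one sees on leading terms, and the other moves are invertible. The rank of the state space, and its algebra structure up to change of coefficients, are invariants of an equivalence class.

\begin{theorem}\label{main}
For any two models $\Y$ and $\Y'$ of a projective variety $X$, the CohFTs $\GW(\Y/X)$ and $\GW(\Y'/X)$ are equivalent.
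\end{theorem}

We write $\GW(X)$ for the common equivalence class. The proof is given in Section \ref{proofsec}.

\section{Applications}\label{applications}

\subsection{Minimal models}

\begin{theorem}\label{minimal}
Let $\pi:\Y\to X$ be a model such that $K_\Y\cdot C\geq0$ for every curve $C$ contracted by $\pi$, and every twisted sector of $\Y$ has age at least $1$. Then $\GW(X)$ is represented by $\Omega^\Y$.
\end{theorem}
\begin{proof}
Write $|a|$ for half the orbifold degree of $a$. By the dimension formula, a term of $a\star_\tau b$ of curve class $\beta$, with insertions $\tau_1,\dots,\tau_m$ taken from $\tau$, has degree
\[
|a|+|b|+\sum_i(|\tau_i|-1)+K_\Y\cdot\beta .
\]
Terms in which some $\tau_i$ is the unit vanish. Every other homogeneous even class has degree at least $1$. At $Q=0$ the displayed degree is therefore at least $|a|+|b|$. The ideal $\ker\epsilon_\Y$ is spanned by the classes of positive degree, so it is nilpotent. Thus the algebra is local and $e_\Y$ is its unit.
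\end{proof}

The hypothesis holds for $\Y=X$ when $X$ is smooth, and for any projective crepant resolution. By the Reid--Tai criterion it holds for the canonical stack of a variety with canonical quotient singularities. It also holds for the minimal resolution of any projective surface.

\subsection{Intersection cohomology}

\begin{theorem}\label{ih}
Let $\pi:Y\to X$ be a projective resolution, put $K=K^\circ_Y$, and let $V$ be the state space of $\GW(Y/X)$ at $Q=0$. Then $V$ is a local Frobenius algebra over $K$ and an $H^*(X,K)$-algebra. As an $H^*(X,K)$-module it has $IH^*(X,K)$ as a direct summand.
\end{theorem}
\begin{proof}
On the spaces of stable maps contracted by $\pi$, all the maps $\pi\circ\ev_i$ coincide. So at $Q=0$ the product is $H^*(X)$-bilinear, which proves the first assertion. For the same reason the projector $P:H^*(Y,K)\to V$, which is multiplication by $e_Y$, is induced by a class in $H_*(Y\times_XY,K)$. By \cite[Section 8.6]{ChG} such a class is an element of
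\[
\bigoplus_j\operatorname{Hom}(R\pi_*K,R\pi_*K[j]).
\]
By the decomposition theorem \cite{BBD} the intersection complex $IC_X$ is a direct summand of $R\pi_*K$. Let $i$ and $p$ be an inclusion and a projection with $pi=1$. The composite $pPi$ has no component with $j<0$, and its component with $j=0$ is a scalar. Restriction to $x$ shows that this scalar is $1$, because $\epsilon_Y\circ P=\epsilon_Y$. The other components raise degree. So $pPi$ is an $H^*(X)$-linear automorphism of $IH^*(X,K)$ which factors through $V$.
\end{proof}

\subsection{Ordinary double points}
We compute the rank for a class of singularities which are not quotient singularities and have no crepant resolution.

\begin{proposition}\label{nodes}
Let $X$ have even dimension $n\geq4$, and let its only singularities be $s\geq1$ ordinary double points. Then $\GW(X)$ has rank $\dim IH^*(X)+s$.
\end{proposition}
\begin{proof}
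Let $Y$ be the blow-up of the singular points. Each exceptional divisor $E_j$ is a quadric $E$ of odd dimension $n-1$, with $H^*(E)=\com[h]/(h^n)$ and normal bundle $\mathcal O(-1)$. The decomposition theorem gives
\[
\dim H^*(Y)=\dim IH^*(X)+s(n-1).
\]
We must show that the non-dominant factors have total rank $s(n-2)$. We work at $Q=0$.

Restriction to $E_j$ is surjective, and it is a homomorphism from $(H^*(Y),\star_\tau)$ to an algebra $A_j$ on $H^*(E)$. The product of $A_j$ depends only on $\theta=\tau|_{E_j}$ and the Novikov variable $q$ of a line. Its quantum terms are $-h$ times those of $E$, twisted by the Euler class of $H^1(C,\mathcal O(-1))$. A class which vanishes on every $E_j$ multiplies by the cup product. It is therefore killed by a power of $\ker\epsilon_Y$, and lies in the dominant factor. The quotient by these classes is the fibre product of the $A_j$ along their characters $\epsilon$. So it suffices to show that the factor of $A_j$ at $\epsilon$ has rank two.

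First take $\theta=0$. As $q$ has degree $n-2$, only lines contribute to multiplication by $h$, and for lines the twisting is trivial. In the small quantum cohomology of $E$, the only quantum terms of $h\star h^i$ are $2q$ for $i=n-2$ and $2qh$ for $i=n-1$. So in $A_j$ we have
\[
h\star h^i=h^{i+1}\ \ (i\leq n-3),\qquad h\star h^{n-2}=h^{n-1}-2qh,\qquad h\star h^{n-1}=-2qh^2 .
\]
The algebra is generated by $h$, with the relation
\begin{equation}\label{quadric}
h^{\star2}\star\big(h^{\star(n-2)}+4q\big)=0 .
\end{equation}
It is the product of the dual numbers, which form the factor at $\epsilon$, and a reduced algebra of rank $n-2$.

It remains to see that the first factor does not split for generic $\theta$. The structure constants are homogeneous and their Taylor coefficients are polynomials in $q$, so we may put $q=1$. They are the second derivatives of a vector-valued function of $\theta$, so they define a formal $F$-manifold. By \cite[Theorem 2.11]{He}, whose proof applies to formal germs, this $F$-manifold is a product of $n-2$ lines and a two-dimensional $F$-manifold $M_0$. The plane $\theta\in H^0\oplus H^2$ projects isomorphically to $M_0$, since $1$ and $h$ span the dual numbers. Along this plane the divisor equation gives (\ref{quadric}) again, with $q$ replaced by an exponential. So the multiplication of $M_0$ is generically non-reduced.
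\end{proof}

\begin{remark}
If this $X$ has a smoothing, then the rank just found is the total Betti number of the smoothing. We do not know whether the two theories are equivalent.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{proofsec}

\subsection{Overview}
By Lemma \ref{chain} we may assume that $\Y'\to\Y$ is an elementary modification. We realize $\Y$ and $\Y'$ as fixed divisors of a $\com^*$-action on an orbifold $\W$, whose general fibre over $X$ is $\PP^1$. Localization and orbifold Riemann--Roch show that $\GW(\Y/X)$ and $\GW(\Y'/X)$ are both factors of the equivariant theory of $\W$. They correspond to the two points of the spectrum of the equivariant quantum cohomology of $\PP^1$. These points are Galois conjugate over a field of definition of the theory of $\W$, and hence so are the two factors.

\subsection{The master space}
If $\Y'$ is the blow-up along $Z$, let $\W$ be the blow-up of $\Y\times\PP^1$ along $Z\times0$, and put $r=1$. If $\Y'$ is the $r$-th root stack along a divisor $Z$, perform the same blow-up, and let $\W$ be the $r$-th root stack along its exceptional divisor.

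Let $\TT=\com^*$ act on $\PP^1$ with weight $r$. The action lifts to $\W$. Its fixed locus consists of
\begin{enumerate}
\item $\Y\times\infty\cong\Y$;
\item the strict transform of $\Y\times0$, which is $\Y'$;
\item a copy of $Z$, or a $\mu_r$-gerbe over it.
\end{enumerate}
The morphism $\pi:\W\to X$ is $\TT$-invariant, and over a dense open set $U\subset X$ it is the projection $U\times\PP^1\to U$. Fix $x\in U$. Rational divisor classes on $\Y$ and on $\Y'$ extend to $\W$. So the numerical curve classes of each inject into those of $\W$.

Write $H^*_\TT(\mathrm{pt})=\com[\lambda]$. The module $H_\W=H^*_\TT(I\W)$ is free over $\com[\lambda]$. Since $\W$ is proper, its equivariant theory $\Omega^\W=(\tau'z)\Omega^\W_\tau$ is defined over
\[
\Lambda_\W=\com[\lambda][[q]][[\tau,\tau']],
\]
where $\tau$ and $\tau'$ are expanded in a basis of the even part of $H_\W$. For a sufficiently divisible integer $M$ put
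\[
k=\com((\lambda^{-1/M})),\qquad B=k[[q]][[\tau,\tau']]\supset\Lambda_\W .
\]
Call an element of $B$ {\em small} if its value at $q=\tau=\tau'=0$ lies in $\lambda^{-1}\com[[\lambda^{-1}]]$. A power series with complex coefficients can be evaluated at small elements.

\subsection{Localization and Riemann--Roch}
In this section $F$ runs over the components of $\W^\TT$.

\begin{proposition}\label{local}
Over $B$ there is an identity
\begin{equation}\label{locformula}
\Omega^\W=R\Big(\bigoplus_Fc_F\,T_F\,\varphi_F(\Omega^F)\Big).
\end{equation}
Here $R$ is symplectic, $c_F\in k^\times$ acts by rescaling, and $T_F$ is a translation divisible by $z^2$. The homomorphism $\varphi_F:\Lambda_F\to B$ is a substitution
\[
q^\beta\mapsto\chi_F(\beta)q^\beta,\qquad\tau\mapsto\sigma_F,\qquad\tau'\mapsto\sigma'_F,
\]
where $\chi_F$ is a character with values in $k^\times$, and $\sigma_F,\sigma_F'$ have small coordinates. Moreover:
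\begin{enumerate}
\item The Jacobian of $(\sigma_F,\sigma'_F)_F$ with respect to $(\tau,\tau')$ is invertible at $q=\tau=\tau'=0$.
\item Let $R^0$ be the sum of the terms of $R(0)$ whose curve class is contracted by $\pi$. If a class in $H_\W$ vanishes on the fibre over $x$, then so does its image under $R^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first treat $\Omega^\W_\tau$. The aim is to write it as a graph sum and apply Lemma \ref{recognition}.

\smallskip
{\em Step 1: localization.} We use the virtual localization formula \cite{GP}; see \cite{Li} for orbifolds and \cite{MM} for non-isolated orbits. Consider a $\TT$-fixed stable map. A component of its domain which is not mapped into $\W^\TT$ is rational, covers an orbit closure, and has special points only at its two fixed points. Call such a component {\em moving}. Cut the domain at the nodes where a moving component meets a non-moving one. The pieces are {\em vertices}, which are stable maps to some $F$, and {\em chains} of moving components. The smoothing weight at each cut node is nonzero, so the combinatorial type of this decomposition is locally constant on the fixed locus.

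The locus of a given type is obtained by gluing moduli spaces of vertices and of chains over $I\W^\TT$. By the normalization sequence, its virtual class is the pullback along the diagonals of the product of the virtual classes. The inverse Euler class of its virtual normal bundle is a product of three kinds of factors:
\begin{itemize}
\item for a vertex, $1/e_\TT(N_{g,n,\beta})$, where $N$ is the normal bundle of $F$ and $N_{g,n,\beta}=Rf_*\ev^*N$ for the universal curve $f$;
\item for a chain, a class on its own moduli space;
\item for a cut node, a class pulled back from $I\W^\TT$, divided by the sum of the two equivariant cotangent classes.
\end{itemize}
We absorb into the last factor the constants coming from the stabilizer of the node, which depend only on its sector. We expand that factor in powers of the cotangent class on the vertex side.

\smallskip
{\em Step 2: Riemann--Roch.} Decompose $N=\bigoplus_aN_a$ by weights. Then
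\[
\frac1{e_\TT(N_{g,n,\beta})}=\prod_a(a\lambda)^{-\rk(N_a)_{g,n,\beta}}\cdot\exp\Big(\sum_a\sum_{j\geq1}\frac{(-1)^j(j-1)!}{(a\lambda)^j}\ch_j(N_a)_{g,n,\beta}\Big).
\]
The rank is $(1-g)\rk N_a+c_1(N_a)\cdot\beta$ minus the ages of $N_a$ at the marked points. Fix logarithms of the weights. The first factor is then $c_F^{g-1}\chi_F(\beta)$ times one scalar for each marked point, depending only on its sector.

Tseng's Grothendieck--Riemann--Roch formula \cite[Section 7.3]{Ts} writes the exponent in the second factor as
\begin{equation}\label{grr}
\kappa(u)+\sum_i\ev_i^*b(\bpsi_i)+\iota_*\ev_{\rm node}^*b'(\bpsi_+,\bpsi_-),\qquad\kappa(u)=f_*\big(\ev^*u(\bpsi_{n+1})\big).
\end{equation}
Here $\iota$ is the map from the space of curves with a distinguished node and branch. The series $u\in H^*(F)[[z]]$, $b\in H_F[[z]]$ and $b'\in H_F[[z,w]]$ do not depend on $(g,n,\beta)$, and their coefficients are $O(\lambda^{-1})$. They are given in \cite{Ts} by Bernoulli polynomials, but only the shape of (\ref{grr}) matters here.

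The formula is pulled back from a smooth base on which the nodal curves form a normal crossings divisor. So it can be exponentiated by the excess intersection formula, as in \cite[Section 2]{JPPZ}. The result is a sum over dual graphs, with $\exp\kappa(u)$ at each vertex and a fixed series in the cotangent classes at each marked point and each edge. Substitute this into Step 1. Each vertex now carries the untwisted virtual class of $F$, multiplied by $c_F^{g-1}\chi_F(\beta)\exp\kappa(u)$.

\smallskip
{\em Step 3: stabilization.} Call a vertex {\em essential} if it is not contracted by the map to $\Mbar_{g,n}$. Chains are always contracted. So the essential vertices are the vertices of a stable graph. The rest of the curve consists of rational trees of three kinds. A tree joins two points on essential vertices, or joins an essential vertex to one of the $n$ marked points, or is a tail attached at one point.

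Integrate over the moduli of these trees and sum over the trees of each kind, trivial ones included. The insertions of $\tau$ on an essential vertex count as tails. In each degree in $(q,\tau)$ only finitely many trees occur. We obtain an edge series, a leg series and a tail series which do not depend on the stable graph. Thus $\Omega^\W_\tau$ is a sum over stable graphs, whose vertices are descendant classes of $\W^\TT$ with any number of tail insertions and with a factor $\exp\kappa(u)$.

That factor can be traded for more insertions. Write $u=u_0+zu_+(z)$. The comparison of cotangent classes under forgetful maps gives the two usual rules. The factor $\exp\kappa(zu_+)$ amounts to inserting any number of copies of $z(1-e^{-u_+})$. The factor $\exp\kappa(u_0)$ amounts to inserting any number of copies of $u_0$, and replacing every other insertion $a$ by $[e^{-u_0/z}a]_+$. Each vertex thereby becomes
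\[
c_F^{g-1}\langle a_1,\dots,a_m\rangle_g^{t},
\]
with $q^\beta$ replaced by $\chi_F(\beta)q^\beta$. The series $t$ does not depend on the graph, and at $q=\tau=0$ it equals $u_0+[e^{-u_0/z}z(1-e^{-u_+})]_+$.

\smallskip
{\em Step 4: ancestors.} Write $t=\sigma+(t-\sigma)$ with $\sigma\in H_F\otimes B$. Treat the insertions of $t-\sigma$ as additional marked points and apply (\ref{km}). We choose $\sigma$ so that
\[
\widetilde T=[S_\sigma(t-\sigma)]_+
\]
has no constant term in $z$. At $q=\tau=0$ the class $\sigma=u_0$ is a solution, because $S_{u_0}=e^{u_0/z}$ there. It gives $\widetilde T=z(1-e^{-u_+})$. The derivative of the equation with respect to $\sigma$ is $-1+O(\lambda^{-1})$. So this solution extends uniquely over $B$, and both $\sigma$ and the linear coefficient $\widetilde T_1$ are small.

Since $\widetilde T$ is divisible by $z$, the classes $\psi_1,\dots,\psi_m$ may be replaced by their pullbacks from $\Mbar_{g,m}$. Hence
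\[
\langle a_1,\dots,a_m\rangle^t_g=(\widetilde T\Omega^F_\sigma)_{g,m}\big([S_\sigma a_1]_+(\psi_1),\dots,[S_\sigma a_m]_+(\psi_m)\big).
\]
We have now written $\Omega^\W_\tau$ as a sum over stable graphs with vertices $\bigoplus_Fc_F\widetilde T\Omega_\sigma^F$ and some leg series $R(z)$.

Let $J:H_\W\otimes k\to\bigoplus_FH_F\otimes k$ be restriction, followed by multiplication by the scalars attached to the sectors in Step 2. It is invertible by the localization theorem. At $q=0$ there are no chains, and a nontrivial tail carries at least two insertions of $\tau$. So at $q=\tau=0$ both $R(0)$ and $\partial\sigma/\partial\tau$ have the form $(1+O(\lambda^{-1}))J$, and both are invertible. By Lemma \ref{recognition}, $R$ is symplectic and
\[
\Omega^\W_\tau=R\Big(\bigoplus_Fc_F\,\widetilde T\,\Omega^F_\sigma\Big).
\]

\smallskip
{\em Step 5: conclusion.} Translate by $\tau'z$. By (\ref{commute}) this replaces $\widetilde T$ by $\widetilde T+zR(z)\tau'$. Write the latter as $\sigma'z+T$ with $T$ divisible by $z^2$. This gives (\ref{locformula}). Assertion (1) holds because $\sigma$ does not depend on $\tau'$ and $\sigma'=\widetilde T_1+R(0)\tau'$.

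For (2), note that $R^0$ is a sum of composites of three kinds of maps. These are restriction to the fixed locus, cup products, and operators $a\mapsto\ev_{2*}(\gamma\cap\ev_1^*a)$, where $\gamma$ is a homology class on a proper space of connected curves contracted by $\pi$. All of them commute with restriction to the preimage of a small ball around $x$.
\end{proof}

\subsection{Exchanging the two ends}
Make the substitution (\ref{subst}) in (\ref{locformula}). Let $K$ be the field of fractions of $B$, and $K_\W^\circ\subset K$ that of $\Lambda_\W$. We now have homomorphisms $\varphi_F:\Lambda_F\to B[[Q]]$. They send $q^\beta$ to $\chi_F(\beta)q^\beta$, and send $\tau,\tau'$ to the series $\sigma_F,\sigma'_F$ with (\ref{subst}) applied.

\begin{lemma}\label{injective}
For $F=\Y$ and $F=\Y'$, the map $\varphi_F$ extends to a change of coefficients $K_F^\circ[[Q]]\to K[[Q]]$.
\end{lemma}
\begin{proof}
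It suffices to show that $\varphi_F$ is injective at $Q=0$, for then nonzero elements are sent to units. At $Q=0$ write $(\sigma,\sigma')=y_0+y$, where $y_0=O(\lambda^{-1})$ is the value at $q=\tau=\tau'=0$. By Proposition \ref{local}(1) we have $B=k[[q]][[y]]$. The image of $\sum_\beta q^\beta f_\beta(\tau,\tau')$ is
\[
\sum_\beta\chi_F(\beta)q^\beta f_\beta\big((y_0+y)_F\big).
\]
Distinct classes $\beta$ stay distinct in $\W$. If $f_\beta\ne0$, then $f_\beta((y_0+y)_F)\ne0$, as one sees by setting $\lambda^{-1}=0$.
\end{proof}

Let $\epsilon_\W:H_\W\to H^*_\TT(\PP^1)$ be restriction to the fibre over $x$. It is surjective. Write $\epsilon_\W(\tau)=t_0+t_1p$, where $p$ is the class of a fixed point, and let $\ell$ be the class of the fibre. At $Q=0$, the curves which contribute over $U$ lie in the fibres of $U\times\PP^1\to U$. So $\epsilon_\W$ is a homomorphism from $(H_\W\otimes K^\circ_\W,\star_\tau)$ at $Q=0$ onto the equivariant quantum cohomology of $\PP^1$,
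\[
L=K_\W^\circ[p]\big/\big(p(p-r\lambda)-q^\ell e^{t_1}\big).
\]

\begin{lemma}\label{field}
$L$ is a field, and it has two embeddings $j_\pm:L\to K$ over $K_\W^\circ$.
\end{lemma}
\begin{proof}
The discriminant is $\delta=r^2\lambda^2+4q^\ell e^{t_1}$. It is a square in $B$, by the binomial series. We claim that it is not a square in $K_\W^\circ$. Choose an ample class $\omega$. Give $q^\beta$ the weight $2\omega\cdot\beta$, give $\lambda$ the weight $\omega\cdot\ell$, and give the coordinates of $\tau,\tau'$ weight $1$. Every nonzero element of $\Lambda_\W$ has a polynomial part of lowest weight, and taking this part is multiplicative. An identity $a^2=\delta b^2$ with $b\neq0$ would make $r^2\lambda^2+4q^\ell$ the square of a rational function. This is impossible, since as a polynomial in $\lambda$ it has simple roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $\epsilon_\W$ extends $L$-linearly to a character $H_\W\otimes L\to L$ of $\star_\tau$ at $Q=0$. Its kernel determines a local factor, hence an idempotent $e$ of $\Omega^\W$ over $L[[Q]]$. Let $\Theta$ be the factor cut out by $e$. At $Q=0$ the algebra $H_\W\otimes K$ has exactly two maximal ideals containing $\ker\epsilon_\W$, since $L\otimes_{K_\W^\circ}K=K\times K$. Their idempotents lift to $j_+(e)$ and $j_-(e)$, which cut out the factors $j_+\Theta$ and $j_-\Theta$.

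On the other hand, (\ref{locformula}) shows that $R^0$ is an isomorphism of algebras $H_\W\otimes K\to\bigoplus_FH_F\otimes K$ at $Q=0$. So the kernels of $\epsilon_\Y\circ R^0$ and $\epsilon_{\Y'}\circ R^0$ are distinct maximal ideals. By Proposition \ref{local}(2) both contain $\ker\epsilon_\W$. They are therefore the two ideals just described. After relabelling $j_\pm$ if necessary, uniqueness of lifts of idempotents gives
\[
R(0)j_+(e)=\varphi_\Y(e_\Y),\qquad R(0)j_-(e)=\varphi_{\Y'}(e_{\Y'}).
\]
By (\ref{locformula}) and Corollary \ref{functorial}, the theory $j_+\Theta$ differs from $\varphi_\Y(\GW(\Y/X))$ by the three operations. In the same way $j_-\Theta$ differs from $\varphi_{\Y'}(\GW(\Y'/X))$. The maps $j_\pm$, $\varphi_\Y$ and $\varphi_{\Y'}$ are changes of coefficients. So both $\GW(\Y/X)$ and $\GW(\Y'/X)$ are equivalent to $\Theta$.
\end{proof}

\appendix

\section{Proof of the splitting theorem}\label{splitproof}

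We prove Theorem \ref{split}. Put $V_1=eV$ and $V_2=(1-e)V$. These are orthogonal, so the two insertions at a node lie in the same $V_i$. We only consider insertions from $V_1$ or $V_2$, and call a list of them {\em mixed} if both occur. A CohFT is a direct sum of theories on $V_1$ and $V_2$ exactly when its mixed classes vanish.

The degree zero part of $\Omega$ depends only on the product of the insertions, so mixed classes vanish in degree zero. Suppose that they vanish in cohomological degrees less than $d$, where $d\geq1$. Let $\mu$ be the degree $d$ part of $\Omega$. We use the following observation throughout. In the degree $d$ part of a gluing formula, a term with two mixed factors vanishes. A term with one mixed factor is $\mu$ on that factor, tensored with the degree zero part of the other.

\subsection{Genus zero}
By Keel \cite{Ke}, the ring $H^*(\Mbar_{0,N})$ is generated by the boundary divisors. So it has no odd part, and a class below the top degree is zero if it vanishes on every boundary divisor. We write $D_S$ for the divisor on which the points of $S$ lie on a rational tail.

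\begin{lemma}\label{zero}
After acting by a symplectic $R$ which does not change $\Omega$ in degrees less than $d$, we have
\[
\mu_{0,m+1}(v_1,\dots,v_m,w)=0,\qquad\mu_{0,m+2}(e,\dots,e,w,w')=0
\]
for all $v_i\in V_1$ and $w,w'\in V_2$.
\end{lemma}
\begin{proof}
We may assume that $d=2l$. Consider the first class. Every boundary divisor is a $D_S$ with $S\subset\{1,\dots,m\}$. The restriction to it is the class of the same kind, with the $v_i$, $i\in S$, replaced by their product, tensored with $1$.

For $m=l+2$ the class has top degree. Call its integral $I(v_1,\dots,v_{l+2};w)$. For $m=l+3$ its integral over $D_S$ vanishes unless $|S|=2$. Pair it with the pullback of the relation $(12|3w)=(13|2w)$ from $\Mbar_{0,4}$. This gives
\[
I(v_1v_2,v_3,\dots;w)=I(v_1v_3,v_2,\dots;w).
\]
Taking $v_2=e$ repeatedly, we find $I(v_1,\dots,v_{l+2};w)=I(v_1\cdots v_{l+2},e,\dots,e;w)$.

Let $\xi$ be an even endomorphism which exchanges $V_1$ and $V_2$ and has adjoint $(-1)^{l+1}\xi$. Its component $V_2\to V_1$ can be prescribed freely. Then $\exp(\xi z^l)$ is symplectic and does not change $\Omega$ below degree $d$. It changes $\mu_{0,m+1}(v_1,\dots,v_m,w)$ by
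\begin{equation}\label{variation}
\eta(v_1\cdots v_m,\xi w)\,\psi_{m+1}^l ,
\end{equation}
because every other leg or edge term contains a mixed vertex of degree zero. Choose $\xi$ so that the new $I$ is zero. The first class then vanishes for $m\leq l+2$, and for larger $m$ by induction, using its boundary restrictions.

Now consider the second class. It vanishes on the divisors which separate $w$ from $w'$, since both sides are mixed. Every other boundary divisor is a $D_S$ with $S\subset\{1,\dots,m\}$. There a node of type $V_2$ contributes zero, by the first part. So the restriction is the class of the same kind with $m-|S|+1$ copies of $e$, tensored with $1$. For $m=l+2$, pair the class with the relation $(12|ww')=(1w|2w')$. This shows that the top-degree class, with $m=l+1$, is zero. Induction on $m$ finishes the proof as before.
\end{proof}

\subsection{All genera}

\begin{lemma}\label{all}
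If the conclusion of Lemma \ref{zero} holds, then all mixed classes vanish in degree $d$.
\end{lemma}
\begin{proof}
Fix $(g,n)$ with $2g-2+n>0$, and insertions $v_1\in V_1$, $v_2\in V_2$, $v_3,\dots,v_n$. Put
\[
\alpha_N=\mu_{g,n+N}(v_1,\dots,v_n,e,\dots,e).
\]
Call the first $n$ points {\em heavy} and the others {\em light}. We prove that $\alpha_N=0$ for all $N\geq0$, by induction on $3g-3+n$.

Let $\mathcal H_N$ be Hassett's space of weighted stable curves \cite{Ha}, with weight $1-\varepsilon$ at the heavy points and total weight less than $\varepsilon$ at the light points, for small $\varepsilon$. It maps to $\Mbar_{g,n}$. Its part over $\M_{g,n}$ is the fibre power $\C^N$ of the smooth proper universal curve $f:\C\to\M_{g,n}$.

\smallskip
{\em The class $\alpha_N$ descends to $\mathcal H_N$.} Lower the weights generically. By \cite[Section 4]{Ha} the reduction $\Mbar_{g,n+N}\to\mathcal H_N$ then factors into blow-ups with smooth centres. There is one for each set $S$ with $|S|\geq3$ which contains at most one heavy point. Its exceptional divisor is the product of its centre with $\PP^{|S|-2}$, and $D_S$ maps to it by a product of birational morphisms. A class descends along such a blow-up if its restriction to the exceptional divisor comes from the centre. So it suffices to see that $\alpha_N|_{D_S}$ has degree zero on the rational factor. If the insertions on that factor are mixed, its class vanishes in degrees at most $d$, by Lemma \ref{zero}. Otherwise they all lie in $V_1$. The other factor is then mixed, and the claim follows from our observation. We keep the name $\alpha_N$ for the descended class.

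\smallskip
{\em The class $\alpha_N$ comes from $H^d_c(\C^N)$.} Let $\Delta=\mathcal H_N\setminus\C^N$. It is covered by the gluing maps of those boundary divisors of $\Mbar_{g,n+N}$ which lie over the boundary of $\Mbar_{g,n}$. In every term of the gluing formula for such a divisor, there is a factor on which the heavy points and nodes already form a mixed list. By induction the class of that factor vanishes in degrees at most $d$. So $\alpha_N$ pulls back to zero on a smooth proper cover of $\Delta$. By Deligne \cite[Proposition 8.2.7]{D}, applied to the coarse spaces, such a class vanishes on $\Delta$ itself. Hence it lifts to $H_c^d(\C^N)$.

\smallskip
{\em The class $\alpha_N$ vanishes.} Let $s_1,s_2:\mathcal H_N\to\mathcal H_{N+1}$ place the last light point at the first and at the second heavy point. Since $ev_1=v_1$ and $ev_2=0$, we have $s_1^*\alpha_{N+1}=\alpha_N$ and $s_2^*\alpha_{N+1}=0$. Thus
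\[
\alpha_N=(s_1^*-s_2^*)^{m}\alpha_{N+m}\qquad\text{for every }m .
\]
The maps $s_i$ restrict to proper maps $\C^N\to\C^{N+1}$. So it is enough to show that, for $m>d$, the operator
\begin{equation}\label{difference}
(s_1^*-s_2^*)^m:H^d_c(\C^{N+m})\to H^d_c(\C^N)
\end{equation}
is zero. The first section splits $Rf_*\rat=\rat\oplus P$, where $P$ has cohomology only in degrees $1$ and $2$. The morphism $s_1^*-s_2^*:Rf_*\rat\to\rat$ vanishes on the summand $\rat$. By the K\"unneth formula, (\ref{difference}) therefore factors through
\[
H^d_c\big(\M_{g,n},(Rf_*\rat)^{\otimes N}\otimes P^{\otimes m}\big).
\]
This group is zero, because the complex lies in degrees at least $m$.
\end{proof}

\subsection{End of the proof}
Apply Lemmas \ref{zero} and \ref{all} for $d=1,2,\dots$. The product of the matrices $\exp(\xi z^l)$ used converges $z$-adically. It carries $\Omega$ to a direct sum, which proves part (1) of Theorem \ref{split}.

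For part (2), suppose that $R$ is not block diagonal. After absorbing a block diagonal symplectic factor into $\Omega_1\oplus\Omega_2$, we may assume that $R=1+\xi z^l+\cdots$, where $\xi\neq0$ exchanges $V_1$ and $V_2$. Since the adjoint of $\xi$ is $\pm\xi$, its component $V_2\to V_1$ is nonzero. By (\ref{variation}) with $m=l+2$, the theory $R(\Omega_1\oplus\Omega_2)$ then has a nonzero mixed class. This is a contradiction.\qed

\end{document}
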